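\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\p}{\partial_{\infty}}
\newcommand{\pM}{\partial_{M}}
\newcommand{\oX}{\overline{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Locally connected boundaries of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The boundary of a one-ended hyperbolic group is locally connected. A $\CAT(0)$ group can have many visual boundaries, and they need not be locally connected. We prove that if the Morse boundary of a $\CAT(0)$ group is nonempty and connected, then all of its visual boundaries are locally connected, and they all have the same finite graph minors. A nonempty Morse boundary is connected exactly when no closed Tits ball of radius $\pi$ separates the visual boundary. We also characterize local connectivity for an arbitrary one-ended $\CAT(0)$ group using Tits balls of radius less than $\pi$, and we show that if it fails, then the group splits or preserves a component of the Tits boundary.

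\medskip
\noindent
\textbf{AMS classification numbers}. Primary: 20F65. Secondary: 20F67, 20E08, 54F15.
\end{abstract}

\section{Introduction}

Bestvina and Mess~\cite{BM} proved that the boundary of a one-ended hyperbolic group is locally connected provided it has no cut point, and Bowditch~\cite{Bow} and Swarup~\cite{Swa} proved that there is never a cut point. Boundaries of one-ended $\CAT(0)$ groups have no cut points either~\cite{Swe,PS}, but local connectivity already fails for $F_2\times\mathbb Z$. Furthermore, a $\CAT(0)$ group can have non-homeomorphic boundaries~\cite{CK}. Schreve and Stark~\cite{SS} found a group with two boundaries, only one of which contains a nonplanar graph, and neither of which is locally connected.

So one would like to know when a $\CAT(0)$ boundary is locally connected, and whether this can be read off from the group. In this paper we give an answer in terms of the Morse boundary $\pM X$ of Charney and Sultan~\cite{CS}, which is a quasi-isometry invariant. We assume nothing about the dimension of the space or the arrangement of its flats.

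\begin{Theorem}\label{t:main}
Let $G$ be a one-ended $\CAT(0)$ group whose Morse boundary is nonempty and connected. Then every visual boundary of every $\CAT(0)$ group quasi-isometric to $G$ is locally connected. If a finite graph $\Gamma$ embeds in one of these boundaries, then each of them contains a finite graph with $\Gamma$ as a minor.
\end{Theorem}

In particular, for these groups either every boundary contains a nonplanar graph or none does. The hypothesis can be checked on any one visual boundary.

\begin{Theorem}\label{t:morse}
Suppose a one-ended group acts geometrically on a $\CAT(0)$ space $X$ with $\pM X\neq\emptyset$. The following are equivalent.
\begin{enumerate}[\upshape (1)]
\item $\pM X$ is connected.
\item No closed Tits ball of radius $\pi$ separates $\p X$.
\item For every $\epsilon>0$, any two sufficiently close points of $\p X$ are joined by a path of diameter less than $\epsilon$ which, after its non-Morse endpoints are removed, is continuous as a map to $\pM X$.
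\item $\pM X$ is path connected.
\end{enumerate}
\end{Theorem}

If $X$ is hyperbolic, Tits balls are points and $(2)\Rightarrow(3)$ is the theorem of Bestvina and Mess. Condition (2) is not necessary for local connectivity, as a closed nonpositively curved graph manifold shows. The exact condition involves smaller balls. We write $B(\eta,r)$ for the closed Tits ball.

\begin{Theorem}\label{t:criterion}
Suppose a one-ended group acts geometrically on a $\CAT(0)$ space $X$. Then $\p X$ is locally connected if and only if for every $r<\pi$ there is $s<\pi$ so that, for all $\eta\in\p X$, any two points outside $B(\eta,s)$ lie in a subcontinuum of $\p X-B(\eta,r)$.
\end{Theorem}

Mihalik and Ruane~\cite{MR} showed that certain splittings of a group force all of its boundaries to be non-locally connected. The next theorem is a partial converse.

\begin{Theorem}\label{t:split}
Suppose a one-ended group $G$ acts geometrically on a $\CAT(0)$ space $X$, and that $\pM X$ is empty or disconnected. This is the case if some boundary of $G$ is not locally connected. Then either $G$ preserves a Tits component of $\p X$, or $G$ splits over a subgroup which virtually preserves one.
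\end{Theorem}

Both alternatives are needed. Uniform lattices in thick $\widetilde A_2$ buildings have non-locally connected boundary and do not split, while the non-locally connected examples with isolated flats in~\cite{HR} preserve no Tits component.

\begin{Corollary}\label{c:examples}
Suppose a one-ended group $G$ acts geometrically on a $\CAT(0)$ space $X$. Then Theorem~\ref{t:main} applies to $G$ in each of the following cases.
\begin{enumerate}[\upshape (i)]
\item $G$ has Serre's property FA and preserves no Tits component of $\p X$.
\item $G$ is hyperbolic relative to proper one-ended subgroups, and its Bowditch boundary has no cut point.
\end{enumerate}
\end{Corollary}

\begin{Corollary}\label{c:onedim}
Let $G$ be as in Theorem~\ref{t:main}. Suppose $G$ has a one-dimensional boundary and does not split over a two-ended subgroup. Then all visual boundaries of $G$ are homeomorphic to each other, and each is a circle, a Sierpi\'nski carpet, or a Menger curve.
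\end{Corollary}

We do not settle the invariance of local connectivity in general.

\begin{Question}
Can a $\CAT(0)$ group with empty or disconnected Morse boundary have one boundary which is locally connected and another which is not?
\end{Question}

The earlier sufficient conditions for local connectivity that we know concern special classes of $\CAT(0)$ groups. Mihalik, Ruane, and Tschantz~\cite{MRT} and Camp and Mihalik~\cite{CM} treated families of right-angled Coxeter groups, and Cordes and Levcovitz~\cite{CL} gave related conditions for the Morse boundary of a Coxeter group to be connected. Hruska and Ruane~\cite{HR} obtained a complete characterization for groups with isolated flats, which includes Corollary~\ref{c:examples}(ii) when the peripheral subgroups are virtually abelian. Corollary~\ref{c:onedim} is due to Kapovich and Kleiner~\cite{KK} for hyperbolic groups and to Haulmark~\cite{Hau} for groups with isolated flats.

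We build paths by repeated subdivision, as in~\cite{BM}. Geoghegan and Swenson~\cite{GS} used a similar compactness argument to relate semistability to separation by Tits balls of radius $\pi/2$. The difficulty in a $\CAT(0)$ space is that the bounded errors made in successive subdivisions can accumulate, since a path can spiral inside a flat. We prevent this with an inequality for distances to convex sets, Lemma~\ref{l:gain}, which can be iterated without loss.

In Section~2 we collect background and prove this inequality. We prove Theorem~\ref{t:morse} in Section~3, and deduce Theorem~\ref{t:main} and Corollary~\ref{c:onedim} in Section~4. Section~5 contains the proof of Theorem~\ref{t:criterion}, and Section~6 the proofs of Theorem~\ref{t:split} and Corollary~\ref{c:examples}.

\section{Tits balls and Morse rays}

Throughout, $G$ is a one-ended group acting geometrically on a proper $\CAT(0)$ space $X$. So $\p X$ is a continuum, $G$ is finitely presented, and the finite subgroups of $G$ have bounded order. Our general references are~\cite{BH,Bal}.

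\begin{Notation}
Let $\oX=X\cup\p X$. Fix $p\in X$ and $C\geq1$ so that the translates of the closed ball $K$ of radius $C$ about $p$ cover $X$. For $\xi\in\p X$, let $\xi(t)$ be the point of the ray $[p,\xi)$ at distance $t$ from $p$. We metrize $\p X$ by
\[
\rho(\xi,\zeta)=\sum_{k\geq1}2^{-k}\min\{1,d(\xi(k),\zeta(k))\}.
\]
\end{Notation}

The Tits metric $d_T$ is lower semicontinuous on $\p X\times\p X$, and $\rho\leq2d_T$. A \emph{Tits component} is a maximal set of points at finite Tits distance from each other. Two points of a Tits component are joined by a Tits geodesic, which is a path in $\p X$. Hence each ball $B(\eta,r)$ is a subcontinuum of $\p X$.

\begin{Theorem}[Papasoglu--Swenson~\cite{PS}]\label{t:PS}\
\begin{enumerate}[\upshape (a)]
\item $\p X$ has no cut point. If it has a cut pair, then $G$ splits over a two-ended subgroup or is virtually a surface group.
\item \textup{($\pi$-convergence)} Suppose $g_np\to\zeta$ and $g_n^{-1}p\to\eta$, where $\zeta,\eta\in\p X$, and let $\theta\in[0,\pi]$. If $F\subset\p X-B(\eta,\theta)$ is compact, then every neighborhood of $B(\zeta,\pi-\theta)$ contains $g_nF$ for large $n$.
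\end{enumerate}
\end{Theorem}

\subsection{The Morse boundary}

A geodesic is \emph{$N$-Morse} if every $(\lambda,c)$-quasi-geodesic with endpoints on it stays in its $N(\lambda,c)$-neighborhood. A family of geodesics is \emph{uniformly Morse} if one function $N$ works for all of them. The Morse boundary $\pM X$ is the direct limit over $N$ of the subspaces $\{\xi\mid [p,\xi)\text{ is $N$-Morse}\}$ of $\p X$. Its inclusion into $\p X$ is continuous, and quasi-isometries induce homeomorphisms of Morse boundaries~\cite{CS,Cor}. We use the following standard facts.

\begin{itemize}
\item Morse geodesics are contracting and slim~\cite{CS}. It follows that a Morse point is a Tits component by itself. Slimness of a line $\ell$ means there is $\kappa$ so that every geodesic from a point $q$ to a point of $\ell$ passes within $\kappa$ of the projection of $q$ to $\ell$.
\item An element $g$ has \emph{rank one} if it has an axis which bounds no flat half-plane. This axis is Morse~\cite{BFu}, and $g$ acts on $\p X$ with north--south dynamics~\cite[Lemma~III.3.3]{Bal}.
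\item If $\p X$ has more than one Tits component, then $G$ has a rank one element~\cite{BB}. So both conditions are equivalent to $\pM X\neq\emptyset$. When they hold, $G$ contains a nonabelian free group, $G$ acts minimally on $\p X$, and the endpoint pairs $(g^-,g^+)$ of rank one elements are dense in $\p X\times\p X$~\cite{Ham}.
\end{itemize}

The next lemma is well known, and we include a proof for the sake of the uniformity.

\begin{lemma}\label{l:uniform}
Let $\mathcal R$ be a family of geodesic rays in $X$. Suppose no line which is a limit of $G$-translates of subsegments of these rays bounds a flat half-plane. Then $\mathcal R$ is uniformly Morse.
\end{lemma}

\begin{proof}
By cocompactness, there is $T$ so that no limit of translates of subsegments of length $T$ is the base of a flat half-strip $[0,T]\times[0,\infty)$.

We claim that for each $\Lambda$ there is $t$ with the following property. If $d(u,v)\leq\Lambda$ and $u$ is at distance at least $t$ from a ray in $\mathcal R$, then the projections of $u$ and $v$ to this ray are at most $T$ apart. Otherwise, take counterexamples with $t\to\infty$ and translate the projections into a compact set. In the limit we obtain a segment of length at least $T$, and two asymptotic rays leaving its endpoints at angles at least $\pi/2$. These span a flat half-strip~\cite[II.9.3]{BH}, which is a contradiction.

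Now take a quasi-geodesic with endpoints on a ray in $\mathcal R$. We may assume it is a path in which each subpath has length at most $\lambda d+c$, where $d$ is the distance between the ends of the subpath. Let $\Lambda=2\lambda T$. If a maximal subpath outside the $t$-neighborhood of the ray has length $l$, then
\[
l\leq\lambda\bigl(2t+T(l/\Lambda+1)\bigr)+c.
\]
This bounds $l$ independently of the ray.
\end{proof}

\subsection{Distances to convex sets}

\begin{lemma}\label{l:gain}
Suppose $d_T(\eta,\zeta)>\pi$. There are neighborhoods $U$ of $\eta$ and $V$ of $\zeta$ in $\oX$ and a constant $E$ so that
\[
d(x,Q)\leq\max\{E,\ d(y,Q)-1\}
\]
whenever $x\in K$, $y\in V\cap X$, and $Q\subset X$ is a closed convex set meeting $U$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $q_n\to\eta$, $y_n\to\zeta$, and closed convex sets $Q_n\ni q_n$ so that the functions $f_n=d(\cdot,Q_n)$ satisfy
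\[
f_n(p)\to\infty\qquad\text{and}\qquad f_n(y_n)\leq f_n(p)+C+1.
\]
Since $d_T(\eta,\zeta)>\pi$, there is a line from $\eta$ to $\zeta$, and no such line bounds a flat half-plane. By~\cite[Lemma~III.3.1]{Bal}, the segments $[q_n,y_n]$ meet a fixed compact set. Parametrize them as $\sigma_n$ with $\sigma_n(0)$ bounded, and pass to a subsequence converging to a line $\sigma$ from $\eta$ to $\zeta$.

The function $f_n\circ\sigma_n$ is convex, nonnegative, and zero at its initial point, so it is nondecreasing. It increases by a bounded amount between $\sigma_n(0)$ and $y_n$, and the distance between these points tends to infinity. By convexity,
\[
f_n(\sigma_n(s))-f_n(\sigma_n(0))\to0\qquad\text{for all }s\in\mathbb R.
\]
Fix $t>0$. A subsequence of the convex sets $\{f_n\leq f_n(\sigma_n(0))-t\}$ converges to a closed convex set which is at distance exactly $t$ from every point of $\sigma$. The projection of $\sigma$ to this set is a parallel line at distance $t$~\cite[II.2.12]{BH}. Since $t$ is arbitrary and $X$ is proper, $\sigma$ bounds a flat half-plane, which is a contradiction.
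\end{proof}

\section{Paths in the Morse boundary}

In this section we prove Theorem~\ref{t:morse}. Assume $\pM X\neq\emptyset$, and let $\cL$ be the set of translates of one rank one axis. Only finitely many of these lines meet any compact set. Enlarge $C$ so that every point of $X$ is within $C$ of a line in $\cL$. Let $\kappa$ be a slimness constant for these lines, and let $D=C+\kappa+1$.

A \emph{mark} at $x\in X$, seen from $q\in X$, is an endpoint $a$ of a line $\ell\in\cL$ so that
\[
d(x,\ell)\leq C\qquad\text{and}\qquad d(x,[q,a))\leq C+\kappa .
\]
Suppose $d(x,\ell)\leq C$, and the projection of $x$ to $\ell$ lies between the projection $q'$ of $q$ and the endpoint $a$. By slimness and convexity, $[q,a)$ passes within $\kappa$ of every point of $[q',a)$, so $a$ is a mark at $x$. In particular, there is a mark at every point.

A \emph{fork} at $x$ is a pair $(a,b)$ of marks, seen from $p$, at two points within distance $1$ of $x$. The rays $[p,a)$ and $[p,b)$ then pass within $D$ of $x$.

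\begin{lemma}\label{l:subdivide}
Suppose no closed Tits ball of radius $\pi$ separates $\p X$. There are constants $L$ and $R>E\geq D$ with the following property. If $(a,b)$ is a fork at $x$ and $d(p,x)\geq R$, then there are points $a=a_0,a_1,\dots,a_m=b$ in $\p X$ and $y_1,\dots,y_m$ in $X$, with $m\geq2$, so that $(a_{i-1},a_i)$ is a fork at $y_i$, $d(x,y_i)\leq L$, and
\begin{equation}\label{e:gain}
d(x,Q)\leq\max\{E,\ d(y_i,Q)-1\}\quad\text{for all closed convex }Q\ni p.
\end{equation}
\end{lemma}

\begin{proof}
Translate $x$ into $K$, and let $q$ be the image of $p$. There are now only finitely many possibilities for $a$ and $b$, so we may fix them, together with lines $\ell_a,\ell_b\in\cL$ ending at them. Let $P$ be the set of all $q\in X$ for which $[q,a)$ and $[q,b)$ pass within $D$ of $K$. Let $\eta\in\p X$ be a limit point of $P$. We will find constants $L$ and $E$ which work for all $q$ in a neighborhood of $\eta$. This suffices, because finitely many such neighborhoods cover all but a bounded subset of $P$.

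There are lines from $\eta$ to $a$ and to $b$, so $\eta\neq a,b$. Since $a$ and $b$ are Morse, they lie in the connected set $\p X-B(\eta,\pi)$. For each $\zeta$ in this set, take $U_\zeta$, $V_\zeta$, and $E_\zeta$ from Lemma~\ref{l:gain}. Choose a smaller open neighborhood $V'_\zeta$ of $\zeta$ so that any two points of $V'_\zeta\cap X$ are joined by a path in $V_\zeta\cap X$. By connectedness, there are $a=\zeta_1,\dots,\zeta_k=b$ so that consecutive sets $V'_{\zeta_j}$ intersect. Let $U=\bigcap U_{\zeta_j}$ and $E=\max\{D,E_{\zeta_1},\dots,E_{\zeta_k}\}$.

By slimness, a sequence whose projections to $\ell_a$ converge to $a$ must itself converge to $a$. So after shrinking $U$, we can find a point of $\ell_a\cap V'_a$ at which $a$ is a mark as seen from every $q\in U\cap X$. Do the same for $b$. Join these two points by a path in $X\cap\bigcup V_{\zeta_j}$, and subdivide it by points $y_0,\dots,y_m$ with $m\geq2$ and $d(y_{i-1},y_i)\leq1$. These points do not depend on $q$, so they determine $L$.

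Given $q\in U\cap X$, let $a_0=a$ and $a_m=b$, and for $0<i<m$ let $a_i$ be any mark at $y_i$ seen from $q$. Each $y_i$ lies in some $V_{\zeta_j}$, so \eqref{e:gain} holds after we translate back.
\end{proof}

For $x\neq p$, define the \emph{shadow}
\[
\Sh(x)=\{\zeta\in\p X\mid d(x,[p,\zeta))\leq E\}.
\]
This is a closed set, and by convexity its diameter is at most $8E/d(p,x)$.

\begin{lemma}\label{l:paths}
Under the hypothesis of Lemma~\ref{l:subdivide}, for each fork $(a,b)$ at a point $x$ with $d(p,x)\geq R$ there is a path from $a$ to $b$ in $\Sh(x)$. These paths can be chosen so that the following rays are uniformly Morse: for each fork and each $\zeta$ on its path, the subray of $[p,\zeta)$ starting at the projection of $x$.
\end{lemma}

\begin{proof}
Assign the fork $(a,b)$ to $[0,1]$. Divide $[0,1]$ into $m$ equal intervals, assign to them the forks given by Lemma~\ref{l:subdivide}, and label the division points $a_0,\dots,a_m$. Taking $Q=\{p\}$ in \eqref{e:gain} shows $d(p,y_i)\geq d(p,x)+1$, so we can repeat this forever.

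A nested sequence of intervals, one from each stage, determines points $x=x_0,x_1,x_2,\dots$ with $d(x_j,x_{j+1})\leq L$ and $d(p,x_j)\geq R+j$, which satisfy
\begin{equation}\label{e:chain}
d(x_j,Q)\leq\max\{E,\ d(x_{j+1},Q)-1\}\quad\text{for all closed convex }Q\ni p.
\end{equation}
Taking $Q$ to be a ray from $p$, we see that $\Sh(x_{j+1})\subset\Sh(x_j)$. Therefore all labels which ever appear in the $j$th interval lie in $\Sh(x_j)$. So the labeling is uniformly continuous, and extends to a path from $a$ to $b$ in $\Sh(x)$. Each point $\zeta$ of this path lies in $\bigcap_j\Sh(x_j)$ for some sequence as above. Every point of the subray for $\zeta$ is then within $E+L$ of some $x_j$.

To see that the subrays are uniformly Morse we use Lemma~\ref{l:uniform}. Suppose translates of subsegments by elements $h_n\in G$ converge to a line $\sigma$ which bounds a flat half-plane. Then $h_np\to\sigma(-\infty)$. Let $w$ be the point of the half-plane at height $t=2E+2$ above $\sigma(0)$. The segments $Q_n=[h_np,w]$ converge to a ray parallel to $\sigma$ at height $t$.

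Let $(x_j^n)$ be the $h_n$-translate of the sequence associated to the $n$th subray. Choose $k=k(n)$ with $d(x^n_k,\sigma(0))\leq E+L+1$, and note that $k(n)\to\infty$. Fix an integer $N>2E+L+2$. The points $x_j^n$ with $k-N\leq j\leq k$ stay bounded as $n\to\infty$, and their limits are within $E$ of $\sigma$. So for large $n$ and all such $j$,
\[
d(x_j^n,Q_n)\geq t-E-1>E .
\]
On the other hand, $d(x^n_k,Q_n)\leq t+E+L+1$. Applying \eqref{e:chain} $N$ times gives $t-E-1\leq t+E+L+1-N$, which contradicts the choice of $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:morse}]
$(1)\Rightarrow(2)$. If $\eta$ is Morse, then $B(\eta,\pi)$ is a single point, which does not separate by Theorem~\ref{t:PS}. Otherwise, the Morse points are a dense connected subset of $\p X-B(\eta,\pi)$.

$(2)\Rightarrow(3)$. Let $r\geq R$. If $\alpha$ and $\beta$ are close enough, then $d(\alpha(r),\beta(r))\leq1$. For $i\geq0$, choose marks $a_i$ at $\alpha(r+i)$ and $b_i$ at $\beta(r+i)$, seen from $p$. Lemma~\ref{l:paths} gives a path from $a_i$ to $a_{i+1}$ in $\Sh(\alpha(r+i))$. These shadows contain $\alpha$ and their diameters tend to zero, so the paths concatenate to a path from $a_0$ to $\alpha$. In the same way we join $b_0$ to $\beta$, and we join $a_0$ to $b_0$ in $\Sh(\alpha(r))$. The resulting path from $\alpha$ to $\beta$ has diameter at most $16E/r$.

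The rays from $p$ to the points of any one piece of this path are uniformly Morse. For $\zeta$ on the piece from $a_i$ to $a_{i+1}$, the ray $[p,\zeta)$ consists of a segment in the $2E$-neighborhood of $[p,\alpha)$, followed by one of the subrays in Lemma~\ref{l:paths}. So if $\alpha$ is Morse, these rays are Morse uniformly in $i$. The same holds for $\beta$.

$(3)\Rightarrow(4)$. Since $\p X$ is connected and the Morse points are dense, any two Morse points are joined by an arbitrarily fine chain of Morse points. Apply (3) to consecutive points of the chain.

$(4)\Rightarrow(1)$ is immediate.
\end{proof}

\section{Finite graphs in the boundary}

\begin{lemma}\label{l:graphs}
Suppose $\pM X$ is nonempty and connected. If a finite graph $\Gamma$ embeds in $\p X$, then $\pM X$ contains a finite graph with $\Gamma$ as a minor.
\end{lemma}

\begin{proof}
We may assume $\Gamma$ is simplicial. Let $I_e$ be the closed middle third of an edge $e$, and let $N_v$ be the union of a vertex $v$ and the closed outer thirds containing it. Subdivide $\Gamma$ finely, move each vertex of the subdivision to a nearby Morse point, and apply Theorem~\ref{t:morse}(3) to each small edge. This approximates the embedding by a continuous map $f\colon\Gamma\to\pM X$. If the approximation is close enough, then any two of the sets $I_e$, $N_v$ which are disjoint have disjoint images.

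Each of these images is a Peano continuum. For each edge $e=vw$, choose an arc in $f(I_e)$ which joins $f(N_v)$ to $f(N_w)$ and meets them only at its endpoints. In each $f(N_v)$, choose a finite tree containing the endpoints of the incident arcs. The union of the arcs and trees is a graph, and collapsing the trees gives $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Every $\CAT(0)$ group quasi-isometric to $G$ is one-ended and has the same Morse boundary, so Theorem~\ref{t:morse}(3) holds for each of its visual boundaries. This gives local connectivity. A finite graph in the Morse boundary embeds in each of these visual boundaries, so the second statement follows from Lemma~\ref{l:graphs}.
\end{proof}

If $\Gamma$ has maximum degree three, then any graph with $\Gamma$ as a minor contains a subdivision of $\Gamma$. So such a graph, for example $K_{3,3}$, embeds in all of the boundaries in Theorem~\ref{t:main} or in none.

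\begin{proof}[Proof of Corollary~\ref{c:onedim}]
If $G$ is virtually a surface group, then all of its boundaries are circles. Suppose it is not. Every boundary $\p X$ of $G$ is one-dimensional~\cite{GO}, is locally connected, and has no cut pair by Theorem~\ref{t:PS}.

We claim $\p X$ has no local cut point. Suppose $U$ is a connected open neighborhood of $\xi$, and $U-\{\xi\}$ is the disjoint union of nonempty open sets $U_0$ and $U_1$. For $i=0,1$ there is an arc $J_i\subset U_i\cup\{\xi\}$ starting at $\xi$. By Theorem~\ref{t:morse}(3), $\xi$ must be Morse. Choose $g_n$ with $g_n\xi(n)\in K$. After passing to a subsequence, $g_n[p,\xi)$ converges to a Morse line from a point $\eta'$ to a point $\xi'$. Then $g_n\xi\to\xi'$, and by $\pi$-convergence $g_n\to\eta'$ uniformly on compact subsets of $\p X-\{\xi\}$. So we may assume that $g_nJ_i$ contains points converging to some $c_i\notin\{\xi',\eta'\}$.

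The set $\p X-\{\xi',\eta'\}$ is connected and locally connected, so it contains a continuum $F$ with $c_0$ and $c_1$ in its interior. For large $n$, the continuum $g_n^{-1}F$ lies in $U-\{\xi\}$ and meets both $U_0$ and $U_1$. This contradiction proves the claim.

We finish as in~\cite{KK}. If $\p X$ contains no nonplanar graph, then it is planar by Claytor~\cite{Cla}, and hence a Sierpi\'nski carpet by Whyburn~\cite{Why}. If it contains one, then by north--south dynamics so does every nonempty open subset, and $\p X$ is a Menger curve by Anderson~\cite{And}. By Theorem~\ref{t:main}, the same alternative holds for every $X$.
\end{proof}

\section{A criterion for local connectivity}

In this section the Morse boundary may be empty.

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Suppose first that $\p X$ is locally connected, and let $r<\pi$. By compactness there is $c>0$ with the following property. If two rays leave the same point of $K$ and are at least $2\sin\frac{\pi-r}2$ apart at time $1$, then their endpoints have $\rho$-distance at least $c$. Choose $\delta<c/4$ so that points at distance less than $\delta$ lie in a continuum of diameter less than $c/4$. Choose $s<\pi$ with $4(\pi-s)<\delta$.

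Let $a,b\notin B(\eta,s)$. Choose $g_n$ with $g_n\eta(n)\in K$. Then $g_n^{-1}p\to\eta$, and we may assume $g_np\to\zeta$. By $\pi$-convergence, for large $n$ the points $g_na$ and $g_nb$ have distance less than $\delta/2$ from $\zeta$. So they lie in a continuum $F_n$ within $c/2$ of $\zeta$. Every $\xi\in B(\eta,r)$ satisfies $\angle_{\eta(n)}(p,\xi)\geq\pi-r$, so every limit point of the sets $g_nB(\eta,r)$ has distance at least $c$ from $\zeta$. Thus for large $n$, the continuum $g_n^{-1}F_n$ contains $a$ and $b$ and misses $B(\eta,r)$.

For the converse, fix a small $\epsilon>0$, and let $s$ correspond to $r=\pi-\epsilon$. The space $X$ is almost geodesically complete~\cite{GO}, so every point of $\p X$ is an endpoint of a line. Hence the open sets $\p X-B(a,s)$, for $a\in\p X$, cover $\p X$. Choose finitely many points $a_i$ and closed sets $P_i\subset\oX-B(a_i,s)$ whose interiors cover $\p X$. For all but finitely many $g\in G$ we can choose $i$ with $g^{-1}p\in P_i$, and we set $a(g)=ga_i$.

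Let $S=\{t\in G\mid d(p,tp)\leq2C+1\}$. Suppose $t\in S$ and $\eta\in P_i\cap tP_j\cap\p X$. By hypothesis, $a_i$ and $ta_j$ lie in a continuum $F$ which misses $B(\eta,r)$. By lower semicontinuity, $F$ misses $B(\eta',r)$ for all boundary points $\eta'$ in a closed neighborhood of $\eta$ in $\oX$. Cover each $P_i\cap tP_j\cap\p X$ by the interiors of finitely many such neighborhoods. Given $t\in S$ and $g$ outside a finite set, let $i$ and $j$ be the indices chosen for $g$ and $gt$. Then $g^{-1}p$ lies in one of the neighborhoods for $P_i\cap tP_j$, and we let $F(g,t)$ be the $g$-translate of the corresponding continuum. It contains $a(g)$ and $a(gt)$. Since only finitely many continua are involved, $\pi$-convergence gives:
\begin{equation}\label{e:accumulate}
\text{if $g_np\to\zeta$, then the sets $F(g_n,t)$ accumulate only in $B(\zeta,\epsilon)$.}
\end{equation}

Now fix $\xi\in\p X$. By \eqref{e:accumulate}, there is a neighborhood $V$ of $\xi$ in $\oX$ so that $F(g,t)$ is within $3\epsilon$ of $\xi$ whenever $gp\in V$. Choose $N$ and a neighborhood $W$ of $\xi$ in $\p X$, of diameter less than $\epsilon$, so that for all $\zeta\in W$ we have $d(\zeta(N),\xi(N))\leq1$ and the $C$-neighborhood of $[\zeta(N),\zeta)$ lies in $V$. Fix $g_{-1}$ with $d(g_{-1}p,\xi(N))\leq C$.

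Given $\zeta\in W$, choose $g_k$ with $d(g_kp,\zeta(N+k))\leq C$ for $k\geq0$. The union of the continua $F(g_k,g_k^{-1}g_{k+1})$ over $k\geq-1$ is connected, contains $a(g_{-1})$, and is within $3\epsilon$ of $\xi$. By \eqref{e:accumulate}, its closure meets the continuum $B(\zeta,\epsilon)$. So every point of $W$ is joined to $a(g_{-1})$ by a continuum within $3\epsilon$ of $\xi$. Hence every point of $\p X$ has arbitrarily small connected neighborhoods, and $\p X$ is locally connected.
\end{proof}

When there is a rank one element, the radius $\pi$ is therefore a threshold.

\begin{Corollary}
Suppose $\pM X\neq\emptyset$. If no closed Tits ball of radius $\pi$ separates $\p X$, then $\p X$ is locally connected. If a closed Tits ball of radius less than $\pi$ separates $\p X$, then it is not.
\end{Corollary}

\begin{proof}
The first statement is contained in Theorem~\ref{t:morse}. If $B(\eta,r)$ separates, then there are Morse points on both sides. These lie outside $B(\eta,s)$ for every $s$, so Theorem~\ref{t:criterion} applies when $r<\pi$.
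\end{proof}

\section{Splittings if the Morse boundary is not connected}

We now prove Theorem~\ref{t:split}. We adapt the treatment of cut points in~\cite{Bow,Swe,PS}, with Tits components in place of points. Some care is needed because Tits components need not be closed.

If $\pM X$ is empty, then $\p X$ is a single Tits component and there is nothing to prove. So by Theorem~\ref{t:morse}, we may assume $G$ has a rank one element and some $B(\eta,\pi)$ separates $\p X$. Let $Z$ be the Tits component of $\eta$. By Theorem~\ref{t:PS}, $Z$ is not a single point, so it contains no Morse point. Assume $Z$ is not $G$-invariant, and let $\cZ$ be its set of translates. Any other member of $\cZ$ lies on one side of $B(\eta,\pi)$. By north--south dynamics, it follows that every nonempty open subset of $\p X$ contains a member of $\cZ$.

\subsection{Branches}

A \emph{cut} at $Y\in\cZ$ is a decomposition $\p X=U\sqcup S\sqcup V$, where $S\subset Y$ and the \emph{sides} $U$ and $V$ are nonempty and open. Each member of $\cZ-\{Y\}$ is connected, so it lies in one side. A \emph{branch} with \emph{base} $Y$ is a maximal subset of $\cZ-\{Y\}$ whose members lie on the same side of every cut at $Y$. We say $Y$ \emph{separates} two members of $\cZ$ if they lie in different branches at $Y$. Two subsets of $\cZ$ are \emph{nested} if one of them or its complement is disjoint from the other or its complement.

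\begin{lemma}\label{l:nested}
Let $Y_1\neq Y_2$ be members of $\cZ$. Every member of $\cZ$ lies in the branch at $Y_1$ containing $Y_2$, or in the branch at $Y_2$ containing $Y_1$. Consequently, any two branches are nested, a branch determines its base, and if $A\subsetneq A'$ are branches then the base of $A$ belongs to $A'$.
\end{lemma}

\begin{proof}
Let $U_i\sqcup S_i\sqcup V_i$ be cuts at $Y_i$ with $Y_2\subset U_1$ and $Y_1\subset U_2$. The closed set $(S_1\cup V_1)\cap(S_2\cup V_2)$ equals the open set $V_1\cap V_2$. Since $\p X$ is connected,
\begin{equation}\label{e:disjoint}
(S_1\cup V_1)\cap(S_2\cup V_2)=\emptyset .
\end{equation}
This proves the first statement. It implies that a branch at $Y_1$ which does not contain $Y_2$ lies in the branch at $Y_2$ containing $Y_1$. The remaining statements follow, since distinct branches with the same base are disjoint.
\end{proof}

\begin{lemma}\label{l:skewer}
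Suppose $A$ is a branch and $gA\subsetneq A$. Then for each $Y'\in\cZ$ and all large $k$, we have $g^kY'\in A$ and $g^{-k}Y'\notin A$.
\end{lemma}

\begin{proof}
Let $Y$ be the base of $A$. By Lemma~\ref{l:nested}, $gY\in A$, while $g^{-1}Y\notin A$ because $A\subset g^{-1}A$. So there is a cut at $Y$ with $gY\subset U$ and $g^{-1}Y\subset V$. Applying \eqref{e:disjoint} to this cut and its $g$-translate gives
\[
g(U\cup S)\subset U\qquad\text{and}\qquad g^{-1}(V\cup S)\subset V .
\]
Take a Morse point $a\in U$ other than $g^-$. By $\pi$-convergence $g^ka\to g^+$, so $g^+\in U$. Similarly $g^-\in V$. A Tits path from $g^-$ to $g^+$ would meet $S$, and then $g$ would preserve $Y$. Hence there is no such path, and $g$ has rank one.

The points $g^\pm$ are Morse, so they are not in $Y'$. For large $k$, therefore, $g^kY'$ meets the neighborhood $gU$ of $g^+$ and $g^{-k}Y'$ meets $V$. The first of these gives $g^kY'\in A$ by Lemma~\ref{l:nested}, and the second gives $g^{-k}Y'\notin A$.
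\end{proof}

\begin{lemma}\label{l:finite}
If two distinct members of $\cZ$ separate $Y_1$ from $Y_2$, then only finitely many elements of $G$ preserve both $Y_1$ and $Y_2$.
\end{lemma}

\begin{proof}
Otherwise there are such elements with $g_np\to\zeta$ and $g_n^{-1}p\to\xi$. Choose $z_i\in Y_i-\{\xi\}$, and assume $g_nz_i\to\zeta_i$. By $\pi$-convergence, $\zeta_1$ and $\zeta_2$ lie in $B(\zeta,\pi)$. Given a cut with $Y_1\subset U$ and $Y_2\subset V$, we have $\zeta_1\in U\cup S$ and $\zeta_2\in V\cup S$, so $B(\zeta,\pi)$ meets $S$. Hence $\zeta$ lies in every member of $\cZ$ separating $Y_1$ from $Y_2$, which is a contradiction.
\end{proof}

\subsection{The tree}

An action on an $\mathbb R$-tree is \emph{non-nesting} if no element maps an arc properly into itself. We use two results about a finitely presented group.

\begin{itemize}
\item (Levitt~\cite[Theorem~1]{Lev}) If the group has a non-nesting action by homeomorphisms on an $\mathbb R$-tree $T$ with no global fixed point, then it has an isometric action with no global fixed point on an $\mathbb R$-tree $T_0$. A subgroup fixing an arc of $T_0$ fixes an arc of $T$.
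\item (Bestvina--Feighn~\cite[Theorem~9.5]{BF}) If the group has a nontrivial, minimal, stable isometric action on an $\mathbb R$-tree other than a line, then it splits over an $H$-by-cyclic subgroup, where $H$ fixes an arc. An action whose arc stabilizers have bounded finite order is stable.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:split}]
Suppose $Y_0,Y_\infty\in\cZ$ are separated by some member of $\cZ$. By Lemma~\ref{l:nested}, the members which separate them are linearly ordered by inclusion of their branches containing $Y_\infty$, and exchanging $Y_0$ and $Y_\infty$ reverses the order.

If this order is infinite for some pair, then after a possible exchange we can choose separating members $Y_1,Y_2,\dots$ whose branches $A_n\ni Y_\infty$ strictly decrease. If it is finite for every pair, choose any separated pair and let $Y_1=Y_2=\cdots$ be one separating member. In both cases let $A=\bigcap A_n$. The translates of $A$ are pairwise nested, since if $A$ and $gA$ were not nested, then neither would $A_n$ and $gA_n$ be for large $n$.

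We claim some $g$ satisfies $gA\subsetneq A$. Take a cut at $Y_1$ separating $Y_0$ from $Y_\infty$, and let $U_-$ be the side containing $Y_0$. Take any cut at $Y_\infty$, and let $U_+$ be the side not containing $Y_0$. No member of $A$ meets $U_-$. By Lemma~\ref{l:nested}, each $Y_n$ lies in the same branch at $Y_\infty$ as $Y_0$, and so every member of $\cZ$ contained in $U_+$ belongs to $A-\{Y_\infty\}$. A rank one element with $g(\p X-U_-)\subset U_+$ proves the claim.

\medskip
\noindent\textbf{Case 1) Each pair is separated by finitely many members of $\cZ$.}
Then $A$ is a branch, and only finitely many translates of $A$ contain exactly one of two given members of $\cZ$. So these translates are dual to a simplicial tree, with one edge for each partition $\{gA,\cZ-gA\}$. By the claim, $G$ has unbounded orbits on this tree. An edge stabilizer has a subgroup of index at most two which preserves a branch, and hence its base. This is the required splitting.

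\medskip
\noindent\textbf{Case 2) The $A_n$ strictly decrease.}
We first show that $A$ has finite stabilizer. Suppose $gA=A$. For large $n$, the branches $A_n$ and $gA_n$ both contain $Y_\infty$ and omit $Y_0$, so one contains the other. A strict containment would contradict Lemma~\ref{l:skewer}, since all $g^kY_\infty$ lie in $A$. So $gY_n=Y_n$ for large $n$. By Lemma~\ref{l:finite}, applied to $Y_n$ and $Y_{n+3}$, the finitely generated subgroups of the stabilizer are finite. Their orders are bounded, so the stabilizer is finite.

Next, the conclusion of Lemma~\ref{l:skewer} holds for $A$. Suppose $gA\subsetneq A$. For large $n$, the branches $A_n$ and $gA_n$ intersect, both omit $Y_0$, and $A_n\not\subset gA_n$. Hence $gA_n\subsetneq A_n$. By Lemma~\ref{l:skewer}, there is $k>0$ with $Y_\infty\notin g^kA_n$. For $m\geq n$, the branches $A_m$ and $g^kA_n$ both contain $g^kA$ and omit $Y_0$, so $g^kA_n\subset A_m$. Therefore $g^kA_n\subset A\subset A_n$, and the conclusion for $A$ follows from the one for $A_n$.

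Now we build the dual tree. For each of the countably many partitions $h=\{gA,\cZ-gA\}$, choose a length $w_h>0$, with $\sum w_h<\infty$. Each finite set of partitions is dual to a finite metric tree, and the inverse limit of these trees is a compact $\mathbb R$-tree inside $\prod_h[0,w_h]$. The $\ell^1$ metric induces the product topology, so $G$ acts by homeomorphisms, mapping the factors to each other affinely. Each member of $\cZ$ determines a point. Let $T$ be the union of the arcs between these points. Each partition gives an open edge of $T$, and every nondegenerate arc overlaps an edge. In particular, arc stabilizers are finite.

Any arc of $T$ lies in the subtree spanned by four members of $\cZ$. So if $gA\subsetneq A$, then for large $k$ the arc lies on the $g^{-k}A$ side of the edge for $g^{-k}A$, and on the $\cZ-g^kA$ side of the edge for $g^kA$. Hence $g$ fixes no point of $T$.

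This also shows the action is non-nesting. If $g$ mapped an arc $I$ properly into itself, then $g^2$ would preserve the orientation of $I$ and move some edge which overlaps $I$. Then $g^2$ would map one side of the corresponding partition properly into itself, while all forward translates of the edge would overlap $I$. This contradicts the previous paragraph.

By Levitt's theorem, $G$ acts isometrically on an $\mathbb R$-tree with finite arc stabilizers and no global fixed point. The minimal subtree is not a line, since $G$ contains a nonabelian free group. By Bestvina and Feighn, $G$ splits over a virtually cyclic subgroup, which is infinite because $G$ is one-ended. This subgroup virtually fixes a point of $\p X$, so it virtually preserves a Tits component.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:examples}]
Case (i) is immediate from Theorem~\ref{t:split}.

In case (ii), a theorem of Tran~\cite{Tran} gives an equivariant quotient map $\phi$ from $\p X$ onto the Bowditch boundary, whose fibers are single points and limit sets of peripheral cosets. The fibers are connected, since the peripheral subgroups are one-ended.

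We claim $\phi$ is constant on each Tits geodesic $\gamma$. If not, then $\phi(\gamma)$ is uncountable, so it contains a conical point $z$. There are $g_n\in G$ and $\alpha\neq\beta$ with $g_nz\to\alpha$ and $g_nz'\to\beta$ for all $z'\neq z$. There are points $\xi,\xi'\in\gamma$ at arbitrarily small Tits distance with $\phi(\xi)=z\neq\phi(\xi')$. Since $\rho(g_n\xi,g_n\xi')\leq2d_T(\xi,\xi')$, the disjoint compact sets $\phi^{-1}(\alpha)$ and $\phi^{-1}(\beta)$ are at distance zero, which is impossible.

It follows that $\p X$ has more than one Tits component, so $\pM X\neq\emptyset$, and that each ball $B(\eta,\pi)$ lies in a fiber. The complement of this fiber is connected, because $\phi$ has connected fibers and the Bowditch boundary has no cut point. It is also dense, because $G$ acts minimally on $\p X$ and there are infinitely many fibers. Therefore $\p X-B(\eta,\pi)$ is connected, and $\pM X$ is connected by Theorem~\ref{t:morse}.
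\end{proof}

\end{document}
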